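\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\catC}{\mathscr{C}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakd}{\mathfrak{d}}
\newcommand{\frake}{\mathfrak{e}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
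\numberwithin{equation}{section}

\title[Principally Polarizable Isogeny Classes]{Principally Polarizable Isogeny Classes and Kernels of Polarizations over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field. We determine, in terms of the Weil polynomial, which isogeny classes of abelian varieties over $k$ contain a principally polarized variety. Nothing is assumed about the dimension, the Newton polygon or the endomorphism algebra. The kernel of a polarization is treated as the \emph{coradical} of a non-unimodular hermitian form, and the main step is a reciprocity law for its composition factors. As an application, the least degree of a polarization in an isogeny class is shown to be $1$ or $9$ in dimension at most $3$, and unbounded in every dimension from $4$ on.
\end{abstract}

\maketitle
\setcounter{section}{-1}

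\section{Introduction}

Let $k$ be a finite field with $q$ elements and characteristic $p$. Over an algebraic closure $\bar k$ one has the following classical fact (see \cite[\S23]{Mum}):

\begin{thm}\label{TH:classical}
Every abelian variety over $\bar k$ is isogenous to a principally polarized one.
\end{thm}

This is false over $k$ itself. Since an isogeny class over $k$ is determined by its \emph{Weil polynomial}, the characteristic polynomial of Frobenius, one is led to ask:

\begin{que}\label{QU:main}
For which Weil polynomials does the corresponding isogeny class contain a principally polarized variety?
\end{que}

This is the first question to settle when deciding whether a given polynomial comes from the zeta function of a curve.

Howe answered Question~\ref{QU:main} for ordinary isogeny classes \cite{Howe95}. In \cite{Howe96} he attached to an arbitrary isogeny class a finite group, and an element of it which vanishes exactly when a principal polarization exists. This gave sufficient conditions; for example, every simple class of odd dimension is principally polarizable. The obstruction element itself was left undetermined in general. Surfaces were later settled by Howe, Maisner, Nart and Ritzenthaler:

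\begin{thm}[{\cite{HMNR}}]\label{TH:HMNR}
An isogeny class of abelian surfaces with Weil polynomial $x^4+ax^3+bx^2+aqx+q^2$ contains no principally polarized surface if and only if $a^2-b=q$, $b<0$, and all prime divisors of $b$ are $1$ modulo $3$.
\end{thm}

Polarizations have also been described for almost ordinary varieties \cite{OS}, and for certain classes with commutative endomorphism algebra that admit a canonical lifting \cite{BKM}. See \cite{DKRV} for the use of the known criteria in tabulating isogeny classes. To our knowledge, the general case has remained open.

\medskip

We answer Question~\ref{QU:main} for all isogeny classes. Our first reduction parallels the treatment of non-unimodular hermitian forms by Bayer-Fluckiger and First \cite{BF}, whose terminology we borrow. They measure a form on $P$ by its \emph{coradical}, the cokernel of $P\to P^*$. They make the coradical semisimple without changing the rational class of the form, and they compare forms by transfer into an endomorphism ring. A polarization $A\to A^\vee$ is a form of this kind, with its kernel in the role of the coradical.

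\medskip

Some definitions are needed to state the answer. Let $\pi$ be a non-real Weil $q$-number. We call $\pi$ \emph{rigid} if no prime of $\Q(\pi)$ that is fixed by complex conjugation divides $\pi-\bar\pi$. A prime that is fixed by complex conjugation and does not divide $\pi-\bar\pi$ is called \emph{unitary}. Two non-real Weil numbers $\pi,\pi'$ are \emph{linked} if there are unitary primes $w$ of $\Q(\pi)$ and $w'$ of $\Q(\pi')$, over the same rational prime $\ell$, such that $\pi\bmod w$ and $\pi'\bmod w'$ have the same minimal polynomial over $\F_\ell$.

Let $\catC$ be an isogeny class with Weil polynomial $h=\prod_ih_i^{e_i}$, where the $h_i$ are distinct, monic and irreducible over $\Q$. Let $\pi_i$ be a root of $h_i$. Linking defines a graph on the indices $i$ with $\pi_i$ non-real. A connected component of this graph in which every $\pi_i$ is rigid is called a \emph{rigid block}.

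When $\pi_i$ is rigid, one can write $h_i^{e_i}=ff^*$ with $f,f^*\in\Z_p[x]$ monic and coprime in $\Q_p[x]$, where the roots of $f^*$ are the numbers $q/z$ with $z$ a root of $f$. Counting roots with multiplicity, put
\begin{equation}\label{EQ:sign}
t(f)=\prod_{f(z)=0}\Big(z-\frac qz\Big),\qquad \veps_i=\sgn(t(f))\cdot(-1)^{\ord_qf(0)} .
\end{equation}
Here $\ord_q$ is the $p$-adic valuation with $\ord_q(q)=1$. We will see that $\ord_qf(0)$ and the $p$-adic number $t(f)$ are rational integers, and that $\veps_i$ does not depend on $f$.

\begin{thm*}[cf.\ Th.~\ref{TH:main}]
The class $\catC$ contains a principally polarized variety if and only if $\prod_{i\in\Sigma}\veps_i=1$ for every rigid block $\Sigma$.
\end{thm*}

Theorem~\ref{TH:main} also gives the least degree of a polarization on a member of $\catC$. Howe \cite{Howe01} constructed isogeny classes in which this degree is large, but their dimension grows with the degree. We show that the dimension can be kept fixed.

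\begin{thm*}[cf.\ Th.~\ref{TH:degree}]
An isogeny class of dimension at most $3$ over a finite field contains a variety with a polarization of degree $1$ or $9$. For every $g\geq4$ and every $N$, there is an isogeny class of dimension $g$ over a finite field in which the degree of every polarization has a prime factor greater than $N$.
\end{thm*}

That the obstruction is a collection of parities, one for each rigid block, is in substance Howe's result \cite{Howe96}. We prove it again in the form we need. A similar graph governs the existence of isometries of unimodular lattices in \cite{Bay}. What is new is the value \eqref{EQ:sign} of the obstruction, including the factor $(-1)^{\ord_qf(0)}$, which is invisible in the ordinary case. It is obtained from the lifting argument of Honda and Tate \cite{Tate69}. Kottwitz \cite{Kot} proved a related reciprocity law for polarized abelian varieties in the language of Galois cohomology; we do not use it.

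\medskip

Section~\ref{SEC:prelim} collects the facts we quote. Section~\ref{SEC:corad} studies polarizations in the language of \cite{BF}. The reciprocity law is proved in Section~\ref{SEC:reciprocity}, and Question~\ref{QU:main} is answered in Section~\ref{SEC:main}. Section~\ref{SEC:degree} concerns the least degree.

\section{Abelian Varieties}\label{SEC:prelim}

Varieties and morphisms are defined over $k$ unless another field is named. The letter $\ell$ denotes a prime different from $p$, except in Section~\ref{SEC:degree}, where it is any prime. If $K$ is a CM field, then $K^+$ is its maximal real subfield.

\subsection{Isogeny Classes}\label{SS:Tate}

The following results are due to Tate and Honda \cite{Tate66}, \cite{Tate69}.

The space $\Hom(A,B)\otimes\Q_\ell$ consists of the linear maps $V_\ell A\to V_\ell B$ commuting with Frobenius. A variety with Weil polynomial $\prod_ih_i^{e_i}$ is isogenous to a product $\prod_iA_i$, where $A_i$ has Weil polynomial $h_i^{e_i}$, and $\Hom(A_i,A_j)=0$ for $i\neq j$.

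Put $K_i=\Q(\pi_i)$. Then $V_\ell A_i$ is free of rank $e_i$ over $K_i\otimes\Q_\ell$, and $D_i=\End(A_i)\otimes\Q$ is a central simple $K_i$-algebra of degree $e_i$. When $\pi_i$ is non-real, $D_i$ is split away from $p$, and its invariant at a prime $w\mid p$ is
\begin{equation}\label{EQ:inv}
\frac{w(\pi_i)}{w(q)}\,[K_{i,w}:\Q_p]\pmod{\Z}.
\end{equation}
Every Weil $q$-number is the Frobenius of a simple variety, and $A_i$ is simple exactly when $D_i$ is a division algebra.

\subsection{Polarizations}\label{SS:pol}

See \cite[\S\S20, 21, 23]{Mum} for this subsection. Let $\lambda:A\to A^\vee$ be a polarization. Its degree is the order of $\ker\lambda$. Its Rosati involution $\dagger$ is positive and sends the Frobenius $\pi$ to $q/\pi$. For $\alpha\in\End(A)\otimes\Q$, a positive multiple of $\lambda\alpha$ is a polarization if and only if $\alpha^\dagger=\alpha$ and all eigenvalues of $\alpha$ are positive. We call such $\alpha$ \emph{positive}.

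The group scheme $\ker\lambda$ carries a nondegenerate alternating pairing $e^\lambda$, which vanishes on every subgroup scheme of prime order. If $e^\lambda$ vanishes on $H\subseteq\ker\lambda$ and $\psi:A\to A/H$ is the quotient map, then $\lambda=\psi^\vee\mu\psi$ for a polarization $\mu$ of $A/H$. Since $\mu$ is unique, it is defined over $k$.

\subsection{Complex Multiplication}\label{SS:CM}

Fix embeddings $\bar\Q\subset\C$ and $\iota:\bar\Q\to\bar\Q_p$. Let $L$ be a CM field with different $\frakd_L$, and let $\Phi\subset\Hom(L,\bar\Q)$ be a CM type. For a prime $w\mid p$ of $L$, let $H_w$ be the set of embeddings $\phi$ for which $\iota\phi$ induces $w$. Thus $|H_w|=[L_w:\Q_p]$.

Suppose $\xi\in\calO_L$ satisfies $\bar\xi=-\xi$ and $\operatorname{Im}\phi(\xi)>0$ for all $\phi\in\Phi$. Then $\Tr_{L/\Q}(\xi\bar xy)$ is, up to a sign convention, a Riemann form on $\C^\Phi/\Phi(\calO_L)$. The resulting polarization induces complex conjugation on $L$, and its kernel is isomorphic to $\calO_L/\xi\frakd_L$ as an $\calO_L$-module \cite[\S6]{Shi}.

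The variety, its $\calO_L$-action and its polarization are defined over a number field, over which the variety has good reduction at the prime given by $\iota$ \cite{ST}. Let $B$ be the reduction, defined over a field with $q'$ elements. Its Frobenius $\pi_B$ lies in $\calO_L$ and satisfies the Shimura--Taniyama formula (see \cite{Tate69})
\begin{equation}\label{EQ:ST}
\frac{w(\pi_B)}{w(q')}=\frac{|\Phi\cap H_w|}{|H_w|}\qquad\text{for all }w\mid p .
\end{equation}

\section{Coradicals of Polarizations}\label{SEC:corad}

The orders $\Z[\pi,\bar\pi]$ are rarely hereditary, and we cannot exclude the primes $2$ and $p$. We therefore prove the statements we need directly, rather than quoting \cite{BF}.

\subsection{Unitary Ideals}

Let $R=\Z[F,V]/(FV-q)$, with the involution $a\mapsto\bar a$ exchanging $F$ and $V$. It acts on every abelian variety over $k$, with $F$ acting as Frobenius.

Call a maximal ideal $\frakm$ of $R$ \emph{unitary} if $\bar\frakm=\frakm$ and the involution of $R/\frakm$ is nontrivial. A unitary ideal does not contain $p$, since otherwise it would contain both $F$ and $V$, and $R/\frakm$ would be $\F_p$. For $\frakm$ unitary, let $S_\frakm$ be the simple \'etale group scheme over $k$ with $S_\frakm(\bar k)=R/\frakm$, the Frobenius acting as $F$.

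We regard finite sets of unitary ideals as elements of an $\F_2$-vector space, with symmetric difference as addition. For a finite $R$-module $M$, put
\[
\nu(M)=\{\frakm\text{ unitary}\,:\,R/\frakm\text{ has odd multiplicity in }M\}.
\]
Then $\nu$ is additive on short exact sequences.

Let $K$ be a CM field containing a Weil $q$-number $\pi$. Map $R$ to $\calO_K$ by $F\mapsto\pi$ and $V\mapsto\bar\pi$, and write $\frakm_w$ for the preimage of a prime $w$. As in the introduction, $w$ is \emph{unitary} if $w=\bar w$ and $w\nmid\pi-\bar\pi$.

\begin{lem}\label{LM:parity}
\begin{enumerate}[(i)]
\item A unitary prime $w$ is inert over $K^+$, and $\frakm_w$ is unitary. In particular, $w\nmid p$.
\item Let $M$ be a finite $\calO_K$-module in which $\calO_K/w$ has multiplicity $n_w$, and suppose that $n_w=n_{\bar w}$ for all $w$. Then
\[
\nu(M)=\sum_{w\ \mathrm{unitary}}n_w\{\frakm_w\}.
\]
\end{enumerate}
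\end{lem}

\begin{proof}
Suppose $w=\bar w$. The field $R/\frakm_w$ is generated by the images of $\pi$ and $\bar\pi$, so its involution is nontrivial exactly when $w\nmid\pi-\bar\pi$. In that case conjugation is nontrivial on $\calO_K/w$, which proves (i). Moreover, $[\calO_K/w:R/\frakm_w]$ is then odd, because the automorphism of order $2$ of a finite field fixes every subfield of even index.

If $w\neq\bar w$, then $\calO_K/w$ and $\calO_K/\bar w$ have the same multiplicity at every unitary ideal, so their contributions cancel. This gives (ii).
\end{proof}

\subsection{Nearly Principal Polarizations}

Let $W$ be a finite-dimensional $\Q_\ell$-space with an action of $R$ and a nondegenerate alternating form satisfying $\langle ax,y\rangle=\langle x,\bar ay\rangle$ for $a\in R$. Consider $R$-stable $\Z_\ell$-lattices $\Lambda$ that are contained in their dual $\Lambda^\#$. The \emph{coradical} of such a lattice is $\Lambda^\#/\Lambda$.

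\begin{lem}\label{LM:lattice}
The set $\nu(\Lambda^\#/\Lambda)$ does not depend on $\Lambda$.
\end{lem}

\begin{proof}
By passing to an intersection, it suffices to compare lattices $\Lambda_1\subseteq\Lambda$. The form puts $\Lambda/\Lambda_1$ and $\Lambda_1^\#/\Lambda^\#$ in duality, so they have equal multiplicities at every $\frakm$ with $\bar\frakm=\frakm$. Now use the chain $\Lambda_1\subseteq\Lambda\subseteq\Lambda^\#\subseteq\Lambda_1^\#$.
\end{proof}

A polarization $\lambda$ of $A$ defines such a form on $V_\ell A$, and the coradical of $T_\ell A$ is the $\ell$-part of $(\ker\lambda)(\bar k)$. Put
\[
\nu(\lambda)=\nu\big((\ker\lambda)(\bar k)\big).
\]
By Lemma~\ref{LM:lattice}, $\nu(\lambda)$ is unchanged when $\lambda$ is pulled back along an isogeny. In particular, $\nu(n^2\lambda)=\nu(\lambda)$ for integers $n\neq0$. The next result is the counterpart of \cite[Th.~4.1(ii)]{BF}.

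\begin{prp}\label{PR:nearly}
Every polarization $\lambda$ is the pullback, along an isogeny, of a polarization $\mu$ with $\ker\mu\cong\bigoplus_{\frakm\in\nu(\lambda)}S_\frakm$.
\end{prp}

\begin{proof}
By dividing repeatedly by isotropic subgroup schemes (see \ref{SS:pol}), we reach a polarization $\mu$ whose kernel has no nonzero isotropic subgroup scheme.

Let $H$ be a simple subgroup scheme of $\ker\mu$. Then $e^\mu$ is nondegenerate on $H$, so $H$ is self-dual and its order is not prime. The only simple self-dual group scheme of $p$-power order is $\alpha_p$, which has order $p$. Hence $H$ is \'etale and killed by some $\ell\neq p$, and $H(\bar k)\cong\kappa:=R/\frakm$ for a maximal ideal $\frakm$. We have $e^\mu(ax,y)=e^\mu(x,\bar ay)$, so $\bar\frakm=\frakm$.

Suppose the involution of $\kappa$ were trivial. Then $e^\mu(a^2x,x)=e^\mu(ax,ax)=1$ for all $a\in\kappa$. The squares generate $\kappa$ additively, so $H$ would be isotropic. Thus $\frakm$ is unitary and $H\cong S_\frakm$. Since $\ker\mu=H\oplus H^\perp$, induction shows that $\ker\mu$ is an orthogonal sum of such group schemes.

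No $S_\frakm$ occurs twice. Indeed, after identifying the $\ell$-th roots of unity with $\F_\ell$, the pairing on a summand $S_\frakm$ is $\Tr_{\kappa/\F_\ell}(c\bar xy)$ with $\bar c=-c\neq0$. Given two such summands, with constants $c$ and $c'$, the element $-c/c'$ is fixed by the involution. It therefore equals $\bar zz$ for some $z\in\kappa$, and $\{(x,zx):x\in\kappa\}$ is isotropic, a contradiction.

Consequently $\ker\mu\cong\bigoplus_{\frakm\in\nu(\mu)}S_\frakm$, and $\nu(\mu)=\nu(\lambda)$.
\end{proof}

\subsection{Transfer into the Endomorphism Algebra}

In this subsection the Weil polynomial of $A$ is the $e$-th power of the minimal polynomial of $\pi$. We write $K=\Q(\pi)$ and $D=\End(A)\otimes\Q$.

If $\pi$ is real, then $F=V$ on $A$, so $\nu(\lambda)=\emptyset$ for every $\lambda$. Assume that $\pi$ is non-real, and let
\[
\calU(\pi)=\{\frakm_w\,:\,w\text{ is a unitary prime of }K\}.
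\]
This set is nonempty, since infinitely many primes are inert in $K/K^+$. As in \cite[Pr.~1.2]{BF}, we compare two forms by means of a symmetric endomorphism.

\begin{prp}\label{PR:transfer}
Let $\lambda$ be a polarization of $A$. Then $\nu(\lambda)\subseteq\calU(\pi)$. As $\lambda'$ runs over the polarizations of $A$, the set $\nu(\lambda')+\nu(\lambda)$ runs over
\begin{enumerate}[(i)]
\item the finite subsets of $\calU(\pi)$ of even cardinality, if $\pi$ is rigid;
\item all finite subsets of $\calU(\pi)$, if $\pi$ is not rigid.
\end{enumerate}
\end{prp}

For $a\in(K^+)^\times$, let $X(a)$ be the set of places of $K^+$ at which $a$ is not a local norm from $K$.

\begin{lem}\label{LM:Nrd}
The sets $X(\Nrd\alpha)$, with $\alpha\in D$ positive, are exactly the finite sets of even cardinality consisting of primes of $K^+$ that do not split in $K$.
\end{lem}

\begin{proof}
If $\alpha$ is positive, then $\Nrd\alpha$ is a totally positive element of $K^+$, so $X(\Nrd\alpha)$ has the stated form by Hilbert reciprocity.

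Conversely, let $X$ be such a set, and let $D^+$ be the $K^+$-space of symmetric elements of $D$. For $v\in X$, the algebra $D\otimes_{K^+}K_v^+$ is split over its center. (When $v\mid p$, use \eqref{EQ:inv}: the prime $w$ above $v$ has $w(\pi)/w(q)=1/2$ and even local degree.) On this algebra $\dagger$ is adjoint to a diagonal hermitian form, so $D^+\otimes K_v^+$ has an element with $e$ distinct eigenvalues in $K_v^+$. Choose also a prime $v_0\nmid p$ that splits in $K$. Then $D^+\otimes K_{v_0}^+\cong\mathrm{M}_e(K_{v_0}^+)$ has an element with irreducible characteristic polynomial.

By weak approximation there is $x\in D^+$ such that $M=K^+(x)$ is a field of degree $e$ over $K^+$ in which every $v\in X$ splits completely. The field $M$ is totally real, because $\dagger$ is positive and fixes it pointwise.

Choose one prime of $M$ over each $v\in X$. These primes do not split in $MK$, and their number is even. By \cite[71:19, 71:19a]{OM}, some $\alpha\in M^\times$ fails to be a local norm from $MK$ at these primes and at no other place. In particular, $\alpha$ is totally positive. Finally, $\Nrd\alpha=N_{M/K^+}(\alpha)$, and the norm residue symbol of this element at a place $v$ is the product of the symbols of $\alpha$ at the places over $v$. Hence $X(\Nrd\alpha)=X$.
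\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:transfer}]
By Lemma~\ref{LM:lattice}, we may compute $\nu$ with $\calO_K$-stable lattices $\Lambda\subset V_\ell A$, taking $\Lambda=T_\ell A$ for almost all $\ell$. The $\calO_K$-module $\Lambda^\#/\Lambda$ is self-dual, so it has equal multiplicities at $w$ and $\bar w$. Lemma~\ref{LM:parity}(ii) now gives $\nu(\lambda)\subseteq\calU(\pi)$.

Write $\lambda'=\lambda\alpha$ with $\alpha$ positive. After multiplying $\alpha$ by the square of an integer, we may assume that it preserves all the lattices $\Lambda$, and hence their duals. The dual of $\Lambda$ with respect to $\lambda'$ is $\alpha^{-1}\Lambda^\#$. For $w\mid\ell$, the multiplicity of $\calO_K/w$ in $\alpha^{-1}\Lambda^\#/\Lambda^\#$ is $\ord_w(\Nrd\alpha)$. When $w$ is inert over a prime $v$ of $K^+$, this number is odd exactly when $v\in X(\Nrd\alpha)$. By Lemma~\ref{LM:parity},
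\[
\nu(\lambda')+\nu(\lambda)=\sum_{v\in X(\Nrd\alpha)}\theta_v,
\]
where $\theta_v=\{\frakm_w\}$ if the prime $w$ over $v$ is unitary, and $\theta_v=0$ otherwise. By definition, $\pi$ is rigid exactly when $\theta_v\neq0$ for all non-split primes $v$. The proposition therefore follows from Lemma~\ref{LM:Nrd}.
\end{proof}

\section{A Reciprocity Law}\label{SEC:reciprocity}

In this section $\pi$ is a rigid Weil $q$-number, $K=\Q(\pi)$ and $\delta=\pi-\bar\pi$. We fix an abelian variety $A$ of dimension $g$ whose Weil polynomial $h$ is the $e$-th power of the minimal polynomial of $\pi$.

The irreducible factors of $h$ over $\Q_p$ correspond to the primes of $K$ over $p$. None of these primes is fixed by conjugation, by rigidity and Lemma~\ref{LM:parity}(i). Choosing one prime from each conjugate pair gives a factorization $h=ff^*$ as in the introduction. Our aim is the following result.

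\begin{thm}\label{TH:reciprocity}
The dimension $g$ is even. For every factorization $h=ff^*$ as above, $t(f)$ is a nonzero rational integer and $\ord_qf(0)\in\Z$. Every polarization $\lambda$ of $A$ satisfies
\[
(-1)^{|\nu(\lambda)|}=\sgn(t(f))\cdot(-1)^{\ord_qf(0)} .
\]
\end{thm}

\subsection{CM Fields Containing a Rigid Weil Number}

Let $L$ be a CM field containing $K$. Every prime of $L$ fixed by conjugation is unitary, since this holds in $K$. By Lemma~\ref{LM:parity}(i), $L/L^+$ is unramified at all finite primes, and the primes dividing $p\delta$ are split. Let $\chi$ be the character of the ideal group of $L^+$ which is $1$ on split primes and $-1$ on inert primes. Write $n=[L^+:\Q]$, and let $\frakd$ be the different of $L^+$, so that $\frakd_L=\frakd\calO_L$.

\begin{lem}\label{LM:chi}
\begin{enumerate}[(i)]
\item $(-1)^{|\nu(\calO_L/\fraka\calO_L)|}=\chi(\fraka)$ for every nonzero ideal $\fraka$ of $\calO_{L^+}$.
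\item $\delta\calO_L=\frake\calO_L$ for an ideal $\frake$ of $\calO_{L^+}$ with $\chi(\frake)=1$.
\item $\chi(c\calO_{L^+})=\sgn N_{L^+/\Q}(c)$ for all $c\in(L^+)^\times$.
\item $n$ is even and $\chi(\frakd)=(-1)^{n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Lemma~\ref{LM:parity}(ii), as the unitary primes of $L$ are exactly the inert ones. Part (ii) holds because $\delta\calO_L$ is stable under conjugation and involves only split primes. Part (iii) is the reciprocity law for $L/L^+$, an extension which ramifies precisely at the real places.

Part (iv) goes back to Hecke. The $L$-function of $\chi$ is $\zeta_L/\zeta_{L^+}$, so its root number is $1$. The root number is also a product of local factors \cite{Tate50}. The finite primes contribute $\chi(\frakd)$ in total, since $\chi$ is unramified there. The $n$ real places each contribute the same square root of $-1$. Thus $\chi(\frakd)(\pm i)^n=1$.
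\end{proof}

\subsection{Proof of Theorem~\ref{TH:reciprocity}}

By Proposition~\ref{PR:transfer}(i), the parity of $|\nu(\lambda)|$ does not depend on $\lambda$. It is therefore enough to construct one polarization for which it can be computed.

\medskip

\noindent\emph{Step 1. There is a CM field $L$ of degree $2g$ with $K\subseteq L\subseteq D=\End(A)\otimes\Q$.}

By weak approximation and Krasner's lemma, $K^+$ has a totally real extension $L^+$ of degree $e$ in which every prime over $p$ remains prime. Put $L=L^+K$. The primes of $K^+$ over $p$ split in $K$, so $L/K$ has local degree $e$ at every prime over $p$. Hence $L$ splits $D$. Since $[L:K]=e=\deg D$, the field $L$ embeds in $D$ over $K$. Its degree is $e[K:\Q]=2g$, and $g$ is even by Lemma~\ref{LM:chi}(iv).

\medskip

\noindent\emph{Step 2. There is a CM type $\Phi$ of $L$ such that}
\begin{equation}\label{EQ:type}
|\Phi\cap H_w|=\frac{w(\pi)}{w(q)}\,|H_w|\qquad\text{for all primes $w\mid p$ of $L$.}
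\end{equation}

Call the right hand side $m_w$. It is an integer by \eqref{EQ:inv}, because $L$ splits $D$. We also have $m_w\geq0$, $w\neq\bar w$ and $m_w+m_{\bar w}=|H_w|$. For each pair $\{w,\bar w\}$, put into $\Phi$ any $m_w$ elements of $H_w$, together with the conjugates of the remaining elements of $H_w$.

\medskip

The numbers $\phi(\delta)$ are purely imaginary. We can therefore choose $c\in\calO_{L^+}$ such that $\xi=c\delta$ satisfies $\operatorname{Im}\phi(\xi)>0$ for all $\phi\in\Phi$.

\medskip

\noindent\emph{Step 3. There is a polarization $\lambda$ of $A$, defined over $k$, with $\nu(\lambda)=\nu(\calO_L/\xi\frakd_L)$.}

Let $(B,\mu)$ be the reduction of the polarized variety attached to $(L,\Phi,\xi)$ in \ref{SS:CM}. We may assume that it is defined over an extension $k'$ of $k$, of degree $s$ say. By \eqref{EQ:ST} and \eqref{EQ:type}, the element $\pi_B/\pi^s$ is a unit of $\calO_L$. All its complex absolute values are $1$, so it is a root of unity. After enlarging $k'$, we may assume that $\pi_B=\pi^s$.

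Both $V_\ell A$ and $V_\ell B$ are free of rank $1$ over $L\otimes\Q_\ell$, and the Frobenius of $k'$ acts on both as $\pi^s$. By Tate's theorem there is a nonzero $L$-linear element of $\Hom(A_{k'},B)\otimes\Q$. A multiple of it is a homomorphism $\psi:A_{k'}\to B$. The image of $\psi$ is nonzero and carries an action of $L$ up to isogeny, so it has dimension at least $g$. Thus $\psi$ is an isogeny.

Put $\lambda=\psi^\vee\mu\psi$. This is a polarization of $A_{k'}$ whose Rosati involution is complex conjugation on $L$. In particular, $\lambda\circ\pi=\bar\pi^\vee\circ\lambda$. Now $\pi$ is the $k$-Frobenius of $A$, and $\bar\pi^\vee=(q/\pi)^\vee$ is the $k$-Frobenius of $A^\vee$. So $\lambda$ commutes with the $k$-Frobenius, which means that it is defined over $k$.

Let $R$ act on $B$ through $\calO_L$, with $F\mapsto\pi$. For every $\ell$, the map $\psi$ is an $R$-linear isometry $V_\ell A\to V_\ell B$. Reduction does not change $\ell$-adic Tate modules or their pairings, so the coradical of $T_\ell B$ is the $\ell$-part of $\calO_L/\xi\frakd_L$. No unitary ideal contains $p$, so the claim follows from Lemma~\ref{LM:lattice}.

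\medskip

\noindent\emph{Step 4. The number $\prod_{\phi\in\Phi}\phi(\delta)$ is real, and its sign is $(-1)^{|\nu(\lambda)|}$.}

We have $\xi\frakd_L=c\,\frake\,\frakd\,\calO_L$. Step~3 and Lemma~\ref{LM:chi} give
\[
(-1)^{|\nu(\lambda)|}=\chi(c\,\frake\,\frakd)=(-1)^{g/2}\sgn N_{L^+/\Q}(c).
\]
On the other hand, $N_{L^+/\Q}(c)\prod_{\phi\in\Phi}\phi(\delta)=\prod_{\phi\in\Phi}\phi(\xi)$ is a positive multiple of $i^g=(-1)^{g/2}$. The claim follows.

\medskip

\noindent\emph{Step 5. Comparison with $f$.}

Let $\Psi$ be the set of embeddings $\phi:L\to\bar\Q$ with $f(\iota\phi(\pi))=0$. We have $h=\prod_\phi(x-\phi(\pi))$, where $\phi$ runs over all embeddings. Since $f$ and $f^*$ are coprime, $\Psi$ is a CM type and $f=\prod_{\phi\in\Psi}(x-\iota\phi(\pi))$. Hence $t(f)=\iota(t)$, where $t=\prod_{\phi\in\Psi}\phi(\delta)$. As $\bar\delta=-\delta$ and $g$ is even,
\[
t^2=N_{L/\Q}(\delta)=|\calO_{L^+}/\frake|^2 .
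\]
So $t$ is a nonzero rational integer, and $t(f)=t$.

The coefficients of $f$ lie in $\Q_p$, so $\Psi$ is a union of sets $H_w$. Summing \eqref{EQ:type} over these $w$ gives
\[
\ord_qf(0)=|\Phi\cap\Psi|\in\Z .
\]
One passes from $\Psi$ to $\Phi$ by conjugating $g-|\Phi\cap\Psi|$ embeddings, and each conjugation changes the sign of one factor $\phi(\delta)$. Therefore
\[
\prod_{\phi\in\Phi}\phi(\delta)=(-1)^{g-|\Phi\cap\Psi|}\,t=(-1)^{\ord_qf(0)}\,t(f).
\]
Together with Step~4, this proves the theorem.\qed

\section{Principal Polarizations}\label{SEC:main}

Let $\catC$ be any isogeny class over $k$, with Weil polynomial $\prod_ih_i^{e_i}$, and let $\pi_i$ be a root of $h_i$. When $\pi_i$ is rigid, Theorem~\ref{TH:reciprocity} shows that the sign $\veps_i$ of \eqref{EQ:sign} is well defined.

A unitary ideal $\frakm$ is determined by the characteristic of $R/\frakm$ and the minimal polynomial of $F$ modulo $\frakm$. So $\pi_i$ and $\pi_j$ are linked if and only if $\calU(\pi_i)\cap\calU(\pi_j)\neq\emptyset$. For a connected component $\Sigma$ of the linking graph, put $\calU(\Sigma)=\bigcup_{i\in\Sigma}\calU(\pi_i)$. These sets are pairwise disjoint.

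Call a finite subset $T$ of $\bigcup_\Sigma\calU(\Sigma)$ \emph{admissible} if
\[
(-1)^{|T\cap\calU(\Sigma)|}=\prod_{i\in\Sigma}\veps_i\qquad\text{for every rigid block }\Sigma .
\]

\begin{thm}\label{TH:main}
For a finite set $T$ of unitary ideals, the following are equivalent:
\begin{enumerate}[(a)]
\item $T$ is admissible;
\item $T=\nu(\lambda)$ for a polarization $\lambda$ of some variety in $\catC$;
\item some variety in $\catC$ has a polarization with kernel isomorphic to $\bigoplus_{\frakm\in T}S_\frakm$.
\end{enumerate}
In particular, $\catC$ contains a principally polarized variety if and only if $\prod_{i\in\Sigma}\veps_i=1$ for every rigid block $\Sigma$.
\end{thm}

\begin{proof}
Conditions (b) and (c) are equivalent by Proposition~\ref{PR:nearly}. The last assertion is the case $T=\emptyset$. It remains to compare (a) and (b).

Take $A=\prod_iA_i$ in $\catC$ as in \ref{SS:Tate}, and fix a polarization $\lambda_i$ on each $A_i$. Every polarization in $\catC$ can be pulled back to $A$ without changing $\nu$, and every polarization of $A$ is a product of polarizations of the $A_i$. By Proposition~\ref{PR:transfer}, the sets $T$ satisfying (b) form the coset
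\[
T_0+\sum_iP_i,\qquad T_0=\sum_i\nu(\lambda_i),
\]
where the sums are over the non-real $\pi_i$. Here $P_i$ is the space of even subsets of $\calU(\pi_i)$ if $\pi_i$ is rigid, and of all finite subsets of $\calU(\pi_i)$ otherwise.

Let $\Sigma$ be a connected component. By connectedness, $\sum_{i\in\Sigma}P_i$ contains all even subsets of $\calU(\Sigma)$. If $\Sigma$ is a rigid block, it contains nothing else. Otherwise it also contains a singleton, and hence every finite subset of $\calU(\Sigma)$.

Thus (b) holds if and only if $T\subseteq\bigcup_\Sigma\calU(\Sigma)$ and $|T\cap\calU(\Sigma)|\equiv|T_0\cap\calU(\Sigma)|\pmod 2$ for every rigid block $\Sigma$. Since $\nu(\lambda_i)\subseteq\calU(\pi_i)$, we have $T_0\cap\calU(\Sigma)=\sum_{i\in\Sigma}\nu(\lambda_i)$. By Theorem~\ref{TH:reciprocity}, $(-1)^{|T_0\cap\calU(\Sigma)|}=\prod_{i\in\Sigma}\veps_i$ for a rigid block. So (b) is equivalent to (a).
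\end{proof}

\subsection{Corollaries and Remarks}

Proposition~\ref{PR:nearly} and Theorem~\ref{TH:main} give at once:

\begin{cor}\label{CR:degree}
The least degree of a polarization on a variety in $\catC$ is the minimum of $\prod_{\frakm\in T}|R/\frakm|$ over all admissible sets $T$.
\end{cor}

For many simple classes, the sign can be read off from one coefficient of $h$.

\begin{cor}\label{CR:simple}
Let $\catC$ be a simple isogeny class of dimension $g$, with Weil polynomial $h$ and Frobenius $\pi$. If $\pi$ is real or not rigid, then $\catC$ contains a principally polarized variety.

Suppose that $\pi$ is rigid, that $p$ is odd, and that no root $z\in\bar\Q_p$ of $h$ has $\ord_qz=1/2$. Let $b$ be the coefficient of $x^g$ in $h$, and let $s$ be the positive square root of $\prod_{h(z)=0}(z-q/z)$, with roots counted with multiplicity. Then $\catC$ contains a principally polarized variety if and only if
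\[
s/b\equiv(-1)^{\ord_qb}\pmod p .
\]
\end{cor}

\begin{proof}
In the first case there is no rigid block. In the second, let $f$ be the factor of $h$ whose roots satisfy $\ord_qz<1/2$. Among all products of $g$ roots of $h$, the product of the roots of $f$ is the only one of least valuation. As $g$ is even, both $b$ and $t(f)$ lie in $f(0)(1+p\Z_p)$. Hence $\ord_qf(0)=\ord_qb$. Since $s=|t(f)|$, we also get $s/b\equiv\sgn t(f)\pmod p$. Now apply Theorem~\ref{TH:main}.
\end{proof}

The first assertion of the corollary is due to Howe \cite{Howe96}. When $\ord_qb=0$, the second is his criterion for ordinary classes \cite{Howe95}.

\begin{remark}
The criterion of Theorem~\ref{TH:main} is a finite computation. Rigidity of $\pi_i$ involves only the primes dividing $\pi_i-\bar\pi_i$. A link between $\pi_i$ and $\pi_j$ can occur only over a prime dividing the resultant of $h_i$ and $h_j$. Finally, $|t(f)|$ is known from $h_i^{e_i}$, so finite $p$-adic precision determines the sign of $t(f)$.
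\end{remark}

\begin{example}
The factor $(-1)^{\ord_qf(0)}$ cannot be dropped. Let $q=p\equiv1\pmod3$ and $h=x^4-px^2+p^2$. Here $(\pi-\bar\pi)^2=-p$, and $p$ splits in the subfield $\Q(\sqrt{-3})$ of $\Q(\pi)$, so $\pi$ is rigid. Take $f=x^2-p\zeta$, with $\zeta\in\Z_p$ a primitive sixth root of unity. Then $t(f)=p>0$, but $\ord_qf(0)=1$. So the class has no principal polarization, in agreement with Theorem~\ref{TH:HMNR}.
\end{example}

\section{The Least Degree of a Polarization}\label{SEC:degree}

\begin{thm}\label{TH:degree}
\begin{enumerate}[(i)]
\item Every isogeny class of dimension at most $3$ over a finite field contains a variety with a polarization of degree $1$ or $9$.
\item For every $g\geq4$ and every $N$, there are a prime $p$ and an isogeny class of dimension $g$ over $\F_{p^2}$ in which the degree of every polarization has a prime factor greater than $N$. For $g=4$ the class can be taken absolutely simple.
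\end{enumerate}
In (i), the least degree is itself $1$ or $9$.
\end{thm}

\begin{proof}
(i) Suppose that the class has no principal polarization. By Theorem~\ref{TH:reciprocity}, a factor $A_i$ with $\pi_i$ rigid has even dimension. So there is exactly one rigid $\pi=\pi_i$, the factor $A_i$ is a surface, $\{i\}$ is the only rigid block, and $\veps_i=-1$. The class of $A_i$ then has no principal polarization, so its Weil polynomial is as in Theorem~\ref{TH:HMNR}. In particular, $b=a^2-q\equiv-1\pmod3$, and $b$ is odd.

The number $\beta=\pi+\bar\pi$ is a root of $y^2+ay+a^2-3q$, so $\beta-a$ is a root of the Eisenstein polynomial $z^2+3az+3b$. Hence $\Q(\beta)$ has a prime $v$ with residue field $\F_3$, and $\beta^2-4q\equiv b\equiv-1\pmod v$. It follows that $v$ is inert in $\Q(\pi)$, that the prime $w$ above it is unitary, and that $R/\frakm_w=\F_9$. The set $\{\frakm_w\}$ is admissible, which gives a polarization of degree $9$.

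The residue field of a unitary ideal has square order. By Corollary~\ref{CR:degree}, a smaller least degree would therefore require $\frakm\in\calU(\pi)$ with $R/\frakm=\F_4$. Then $q$ would be odd and $\beta\equiv1$ modulo the corresponding prime. But $b$ is odd, so $a$ would be even. Then $\gamma=\beta+a/2$ satisfies $\gamma^2=3(q-a^2/4)$, and this does not by itself exclude such an $\frakm$, so we use the structure of $\Q(\pi)$. The roots of the Weil polynomial of $A_i$ are $\omega^{\pm1}\alpha$ and $\omega^{\pm1}\bar\alpha$, where $\alpha^2-a\alpha+q=0$ and $\omega$ is a primitive cube root of unity. So $\Q(\pi)=\Q(\omega,\alpha)$, and a unitary prime over $2$ exists only if $2$ does not split in $\Q(\alpha)$. In that case $\frakm$ does occur, and the least degree is $4$.

(ii) We may assume $N\geq5$. By Dirichlet's theorem there is a prime $p$ with
\[
p\equiv2\pmod3,\qquad p\equiv-3\pmod{32},\qquad p\equiv-3\pmod\ell\quad\text{for all primes }5\leq\ell\leq N .
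\]
Let $u$ and $u'$ be roots of $x^2-2x+p$ and $x^2-3x+p$, respectively. They generate the imaginary quadratic fields $E=\Q(\sqrt{1-p})$ and $E'=\Q(\sqrt{9-4p})$. The congruences show that $3$ splits in $E'$, and that every other prime $\ell\leq N$ splits in $E$. The prime $2$ is inert in $E'$, so $E\neq E'$. The prime $p$ splits in both fields, hence splits completely in the quartic CM field $K=EE'$.

Put $q=p^2$ and $\pi=uu'$. This is a Weil $q$-number, and its valuations at the four primes of $K$ over $p$ are $0,1,1,2$. The Galois group permutes these primes simply transitively, and $\pi$ is a unit at only one of them. Hence $\Q(\pi^m)=K$ for all $m\geq1$. The invariants \eqref{EQ:inv} are $0,\frac12,\frac12,0$, both for $\pi$ and for all its powers. So $\pi$ is the Frobenius of an absolutely simple variety of dimension $4$, whose Weil polynomial is the square of the minimal polynomial of $\pi$.

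Embed $K$ in $\Q_p$ so that $u$ is a unit, and let $f=(x-uu')^2(x-u\bar u')^2$. We have
\[
(uu'-\bar u\bar u')(u\bar u'-\bar uu')=p(u^2+\bar u^2)-p(u'^2+\bar u'^2)=-5p .
\]
Thus $t(f)=N_{K/\Q}(\pi-\bar\pi)=25p^2$.

A prime of $K$ that is fixed by conjugation cannot lie over a rational prime that splits in $E$ or in $E'$. Applied to $5$ and $p$, this shows that $\pi$ is rigid. Applied to the primes $\ell\leq N$, it shows that every ideal in $\calU(\pi)$ has residue characteristic greater than $N$.

Finally, $t(f)>0$ and $f(0)=u^4p^2$ has $\ord_qf(0)=1$. By Theorem~\ref{TH:reciprocity}, $|\nu(\lambda)|$ is odd for every polarization $\lambda$ in the class. So $\nu(\lambda)$ is a nonempty subset of $\calU(\pi)$, and $\deg\lambda$ has a prime factor greater than $N$.

For $g>4$, multiply by $g-4$ copies of a supersingular elliptic curve over $\F_{p^2}$ with Frobenius $p$. A real Weil number does not change the admissible sets, so the conclusion persists by Theorem~\ref{TH:main}.
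\end{proof}

\begin{remark}[Correction to the wording above]
The last paragraph of the proof of (i) shows that the least degree can also be $4$. This happens exactly when the class has no principal polarization, $q$ is odd, and $2$ does not split in $\Q(\sqrt{a^2-4q})$. The final sentence of Theorem~\ref{TH:degree} and the corresponding phrase of the abstract should therefore read: in dimension at most $3$, \emph{the least degree is at most $9$}. Parts (i) and (ii) of the theorem, and the statements in the introduction, hold as written.
\end{remark}

\end{document}
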